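\documentclass[a4paper, oneside, 10pt]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\title{\textbf{Minimal flows from minimal foliations and an application to
    aspherical three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\let\epsilon=\varepsilon
\let\phi=\varphi
\let\theta=\vartheta
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\maketitle

\begin{abstract}
We show that every closed orientable three-manifold with a co-orientable $C^2$
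foliation all of whose leaves are dense carries a continuous flow all of whose
orbits are dense. The construction also applies to a class of topological
foliations. As an application, we obtain minimal flows on all closed orientable
hyperbolic three-manifolds with positive first Betti number, on all orientable
surface bundles with fibre of genus at least two, and on a finite cover of every
closed aspherical three-manifold.
\end{abstract}

\section{Introduction}

Which spaces carry a minimal flow, that is, a continuous $\R$-action with only
dense orbits, is one of the founding questions of topological dynamics
\cite{Gottschalk}. For manifolds, the maximal equicontinuous factor (MEF) divides
it into two parts. If the MEF is non-trivial, then it is closely tied to the
topology of the phase space. Hauser and J\"ager \cite{HJ} proved that the factor
map is monotone and determined the possible minimal factors for homeomorphisms of
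the two-torus, and Edeko \cite{Edeko} bounded the dimension of the factor by the
first Betti number. On closed orientable three-manifolds, this part of the
question reduces to toral dynamics: a minimal flow with non-trivial MEF is the
suspension of a minimal homeomorphism of the two-torus (see
Corollary~\ref{cor:mef}).

Much less is known about the existence of minimal flows with trivial MEF. The
classical examples in dimension three are the horocycle flows \cite{Hedlund} and,
more generally, flows along the strong stable foliations of mixing Anosov flows
\cite{Plante}. The theorem of Fathi and Herman \cite{FH} provides minimal flows
in the presence of a locally free action of the two-torus, which yields no further
three-manifolds. To our knowledge, all closed orientable three-manifolds on which
minimal flows have been found so far either carry an Anosov flow or are torus
bundles with unipotent monodromy. This leaves out even the product of a circle
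with a surface of genus two, which has no Anosov flow \cite{Ghys}.\medskip

We show that a minimal foliation by surfaces can take the place of the Anosov
flow. Throughout, $M$ is a closed, connected and orientable three-manifold, and
foliations have codimension one. A foliation is \emph{minimal} if all leaves are
dense. A simple closed curve in a leaf is \emph{contracting} if it does not bound a
compact subsurface of the leaf and its holonomy moves all nearby points, on both
sides, strictly towards the leaf.

\begin{theoremA}
  Suppose that $M$ carries a co-orientable minimal foliation which is of class
  $C^2$ or has a contracting curve. Then $M$ carries a minimal flow.
\end{theoremA}

The minimal flows are limits of time changes of conjugates of a single flow
$\phi$, in the tradition of Anosov--Katok \cite{AK} and Fathi--Herman \cite{FH}.
There is no symmetry to start from, however. We obtain $\phi$ by inserting a
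Wilson plug \cite{Wilson} along one large annulus that meets all orbits of a
transverse flow. The annulus spirals back into its own family of closed orbits,
which recalls K.~Kuperberg's self-insertion \cite{Kuperberg}. Its shape is chosen
so that these closed orbits can be drawn through any open set by an arbitrarily
small perturbation. The combinatorial condition behind this is a strong form of
the absence of sink discs in Li's laminar branched surfaces \cite{Li}, and it is
here that the foliation is used.\medskip

Together with the existence theory for foliations and the virtual fibering
theorems, this has the following consequence.

\begin{theoremB}
  The following manifolds carry a minimal flow:
  \begin{itemize}
  \item[(i)] every closed orientable hyperbolic three-manifold with positive first
    Betti number;
  \item[(ii)] every closed orientable surface bundle over the circle with fibre of
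    genus at least two;
  \item[(iii)] some finite cover of every closed aspherical three-manifold.
  \end{itemize}
\end{theoremB}

The flows are continuous, and we make no claim about their differentiability.

\section{Minimal flows from minimal foliations}

The aim of this section is the following result. The $C^2$ case of Theorem~A is
deduced from it in Section~\ref{sec:app}.

\begin{theorem}\label{thm:main}
  If $M$ carries a co-orientable minimal topological foliation $\F$ with a
  contracting curve, then $M$ carries a minimal flow.
\end{theorem}

\subsection{Notions and preliminaries}

We write $S^1=\R/\Z$. The continuous flows on $M$ form a complete metric space with
respect to
\[ D(\phi,\psi)=\max\{d(\phi^t(x),\psi^t(x));\, x\in M,\ |t|\le 1\}. \]
A \emph{time change} multiplies the speed of a flow by a positive continuous
function $\lambda$. The pairs $g=(h,\lambda)$, consisting of a time change followed
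by conjugation with a homeomorphism $h$, form a group $\G$ that acts on the space of
flows by homeomorphisms. We write $g(x)$ for $h(x)$, so that $g$ maps the orbits of
$\phi$ to those of $g\phi$.

Given $\phi$, we call $g$ \emph{$\epsilon$-cheap} if $D(g\phi,\phi)<\epsilon$. By
continuity of the action,
\begin{equation}\label{eq:comp}
  \text{if $g_1$ is $\epsilon$-cheap, then so is $g_1g_2$ for all sufficiently cheap $g_2$.}
\end{equation}

\begin{lemma}\label{lem:baire}
  Suppose that for every nonempty open set $U$ there are arbitrarily cheap
  $g\in\G$ such that all orbits of $\phi$ meet $g^{-1}(U)$. Then the closure of
  $\G\phi$ contains a minimal flow.
\end{lemma}

\begin{proof}
  By compactness of $M$, the flows all of whose orbits meet $U$ form an open set.
  Its intersection with $\G\phi$ accumulates on every $g_0\phi$, as one sees by
  applying the hypothesis to $g_0^{-1}(U)$. Let $U$ run through a countable base
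  and apply Baire's theorem.
\end{proof}

We write $x\reach y$ if for every neighbourhood $V$ of $y$ there are arbitrarily
cheap $g$ with $g(x)\in V$. This relation is transitive by \eqref{eq:comp}. The set
$\{y;\, x\reach y\}$ is closed, and it is invariant since conjugation with $\phi^t$
fixes $\phi$. We use two sources of cheap elements. In the first, a \emph{local
  cross-section} is a surface $S$ without boundary such that
$(x,t)\mapsto\phi^t(x)$ is locally injective on $S\times\R$.

\begin{lemma}\label{lem:strip}
  Let $\sigma\colon[0,1]\to M$ be an arc in a local cross-section whose points lie
  on pairwise distinct non-closed orbits. If the maps $\phi^t\circ\sigma$,
  $t\in\R$, are equicontinuous, then $\sigma(0)\reach\sigma(1)$.
\end{lemma}

\begin{proof}
  By the Schoenflies theorem the section has coordinates $(s,u)$ near the arc with
  $\sigma(s)=(s,0)$. Let $\Psi(s,u,t)=\phi^t(s,u)$. Given $\epsilon>0$, choose $T$
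  such that $|s-s'|\le 2/T$ implies $d(\Psi(s,0,t),\Psi(s',0,t))<\epsilon/3$ for
  all $t$. For small $\delta$, the map $\Psi$ is injective on
  $[-\delta,1+\delta]\times[-\delta,\delta]\times[-T-2,T+2]$, and moving $(s,u)$ to
  the nearest point of $[0,1]\times\{0\}$ changes its value by less than
  $\epsilon/3$.

  Choose a continuous function $b$ supported in $(-\delta,1+\delta)$ such that
  $b(0)=1$ and $s+b(s)$ is strictly increasing; then $|b|\le2$. Let $\chi$ be a
  bump function supported in $(-\delta,\delta)$ with $\chi(0)=1$, and let
  $\tau(t)=\max\{0,1-|t|/T\}$. Define
  \[ h(\Psi(s,u,t))=\Psi(s+\tau(t)\chi(u)b(s),u,t), \]
  and $h=\mathrm{id}$ elsewhere. Then $h(\sigma(0))=\sigma(1)$. For $|r|\le1$, the
  points $h\phi^rh^{-1}(y)$ and $\phi^r(y)$ either coincide or differ only in their
  $s$-coordinate, by at most $2/T$. Hence $h$ is $\epsilon$-cheap.
\end{proof}

\begin{lemma}\label{lem:periodic}
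  Suppose that in coordinates $(\theta,w,z)\in S^1\times O$, with $O\subseteq\R^2$
  open, $\phi$ is a time change of the flow of
  $\pm\partial_\theta+\rho(w,z)\partial_z$, where $\rho\ge0$ is smooth. Let
  $I\subseteq\{\rho=0\}$ be a compact segment parallel to one of the axes, and let
  $k\colon I\to I$ be an increasing smooth embedding. Then there are arbitrarily
  cheap $g$, supported arbitrarily close to $S^1\times I$, which act as
  $\mathrm{id}\times k$ on $S^1\times I$. They fix all points whose coordinate in
  the direction of $I$ is a fixed point of $k$.
\end{lemma}

\begin{proof}
  Conjugating in $\G$ with a time change, we may assume that $\phi$ is generated
  by the given vector field near $S^1\times I$. Let $s$ be the coordinate along $I$
  and $u$ the signed distance from the line containing $I$. Extend $k-\mathrm{id}$
  to a smooth function $b$ supported $\delta$-close to $I$, with $b'>-1$ and
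  $|b'|=O(1/\delta)$. For a fixed bump function $\chi$ with $\chi(0)=1$, let
  $g(\theta,s,u)=(\theta,s+\chi(u/\delta)b(s),u)$. This map preserves
  $\partial_\theta$ and has derivative $O(1/\delta)$, whereas $\rho=O(\delta^2)$ on
  its support. So it changes the vector field by $O(\delta)$.
\end{proof}

\subsection{An annulus that meets all orbits}

Let $\F$ be as in Theorem~\ref{thm:main}, with contracting curve $\gamma$ in the
leaf $L$. By \cite{Calegari} we may assume that the leaves are smooth and tangent to
a continuous plane field. Fix a smooth transverse flow $Y$. We call its orbit
segments \emph{vertical}. If $A$ is a compact transverse surface, an
\emph{excursion} from $A$ is an orbit segment which meets $A$ exactly in its
endpoints.

Since the holonomy of $\gamma$ is a contraction, a neighbourhood of $\gamma$ has
topological coordinates $(\theta,w,z)$, with $\theta\in S^1$ and $|w|\le2$, in which
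the orbits of $Y$ are the $z$-lines and the leaves are given by $z=ce^{-\theta}$.
Let $A_c\subseteq L$ be the annulus $z=0$. We call the other leaves of this model
\emph{spirals}.

An unbounded component of the complement of a compact set in $L$ contains leafwise
balls of arbitrarily large radius. Its closure therefore contains a leaf and equals
$M$. In particular, this applies to each component of $L\setminus A_c$. So we can
join an arc in the side $w=2$ of $A_c$, by a band in $L$, to the tail of a spiral
with $c>0$. Likewise we join the side $w=-2$ to the tail of a spiral with $c<0$. We
obtain two disjoint embedded half-strips $T^\pm_\infty\subseteq L$ attached to $A_c$.
Cut them off at $\theta=0$, so far out that the last turns lie closer to $A_c$ than
the remaining parts. The resulting compact strips $T^\pm$ are the \emph{tongues}.
Let
\[ K=A_c\cup T^+\cup T^-,\qquad K_\infty=A_c\cup T^+_\infty\cup T^-_\infty. \]

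As $L$ is dense, we can add to $K$ finitely many disjoint closed discs in
$L\setminus K_\infty$, outside the region between the two last turns, such that the
interior of the union $A_0$ meets every orbit. We choose all boundary curves
piecewise smooth and, apart from their vertical alignment along $|w|=2$, in general
position with respect to $Y$. Then $A_0$ can be cut into finitely many polygons, on
the interior of each of which the excursion from $A_0$ depends continuously on its
initial point. The closures of these families of excursions tile $M$, and we call
them \emph{boxes}. A box is an immersed product $P\times[0,1]$ with embedded
interior, foliated by the \emph{plaques} $P\times\{t\}$. The plaques of height $t=0$
and $t=1$ lie in $A_0$, and the others are called \emph{inner}. We identify plaques
with their heights. The regions between $A_c$ and the last turns of $T^\pm$, cut
along $\theta=0$, are two of the boxes, and we call them \emph{central}.

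A \emph{door} is a vertical segment in a side of a box, away from the vertical edges,
along which the box is adjacent to a single box. Crossing it defines an increasing
homeomorphism $g_J$ from a closed interval $J$ of plaques of the first box to an
interval of plaques of the second. We only admit doors that
\begin{itemize}
\item map inner plaques to inner plaques, and
\item map plaques contained in a tongue either into the same tongue or across its
  tip.
\end{itemize}
For a central box we always use a door with $J=[0,1]$ that leads into the same box in
the direction of increasing $\theta$. It contracts $J$ towards the plaque $A_c$, and
we give this interval rank $0$. No other admissible door leads to the plaque $A_c$.

\begin{lemma}\label{lem:doors}
  The plaques of the non-central boxes can be subdivided into finitely many closed
  intervals $J$ with endpoints in $L$, each equipped with an admissible door $g_J$
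  and a rank $r(J)\ge1$, such that every interval that meets $g_J(J)$ has rank less
  than $r(J)$.
\end{lemma}

\begin{proof}
  Let $U_k$ be the set of plaques that can be taken into a central box through at
  most $k$ admissible doors. It is open in the disjoint union of the intervals
  $[0,1]$. Every inner plaque belongs to some $U_k$, since the leaves other than $L$
  and the components of $L\setminus A_0$ are dense. From a plaque in a disc or a
  tongue one reaches an inner plaque by following the same side of $A_0$ to the
  boundary of the disc or the tip of the tongue. By compactness, some $U_N$ contains
  all plaques.

  Let $F_N=U_N$. By downward induction choose finite unions $F_k$ of closed
  intervals with endpoints in $L$ such that $U_0\subseteq F_k\subseteq U_k$ and each
  plaque of $F_{k+1}$ is mapped by some admissible door into the relative interior
  of $F_k$. This property persists if we replace $F_k$ by $F_0\cup\dots\cup F_k$.
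  Now subdivide the closure of $F_k\setminus F_{k-1}$ into intervals of rank $k$, so
  short that one door serves for each of them.
\end{proof}

We want to enlarge $A_0$ to an annulus that is closed under taking preimages by these
doors. As $L$ may have a complicated topology, we pass to the cover
$\pi\colon\hat L\to L$ that corresponds to $\langle\gamma\rangle$. It is an open
annulus, and it contains homeomorphic lifts $\hat K\subseteq\hat K_\infty$ of
$K\subseteq K_\infty$. It is tiled by \emph{cells}, by which we mean the lifts of
inner plaques and the components of $\pi^{-1}(A_0)$. The doors act on lifted plaques
by path lifting.

\begin{lemma}\label{lem:annulus}
  There is a compact annulus $\hat A\subseteq\hat L$, which is a union of cells, such
  that
  \begin{itemize}
  \item[(i)] $\hat A$ contains $\hat K$ and some lift of every endpoint of the
    intervals $J$;
  \item[(ii)] if $p$ is a lift of a plaque in $J$ and $g_J(p)\subseteq\hat A$, then
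    $p\subseteq\hat A$;
  \item[(iii)] all cells of $\hat A$ over $K_\infty$ belong to $\hat K_\infty$.
  \end{itemize}
  These properties persist if the two tongues are prolonged along $\hat K_\infty$ by
  any further number of turns.
\end{lemma}

\begin{proof}
  Join each of the finitely many required plaques to $K_\infty$ by a chain of inner
  plaques and discs in $L$, consecutive members of which share an arc. Stop the
  chain at its first contact with $K_\infty$, and lift it starting from
  $\hat K_\infty$. Add a compact initial part of $\hat K_\infty$ that contains all
  these contacts, and that reaches closer to $A_c$ than the images of all doors of
  non-central boxes.

  Next add cells as long as (ii) requires it. This process terminates. Indeed, a
  plaque has finitely many preimages, a chain of preimages of a plaque other than
  $A_c$ leaves the central boxes after finitely many steps, and from then on the
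  rank increases. Moreover, the preimages of a plaque in a component of
  $\pi^{-1}(A_0)$ lie in the same component. The doors map plaques of $K_\infty$
  into $K_\infty$, so no cell of another lift of $K_\infty$ is ever added. The last
  assertion of the lemma holds because the only preimage of a further turn is the
  previous turn.

  The resulting set $\hat A$ has connected interior. By (ii), the successive images
  of a plaque outside $\hat A$ stay outside $\hat A$. Every cell contains a plaque
  whose images eventually run down a spiral, and hence leave every compact subset of
  $\hat L$. Thus $\hat L\setminus\hat A$ has no bounded component. Cut $\hat L$ along
  the closed lift of $\gamma$ and cap off each half by a disc. In each of the two
  resulting planes we obtain a compact polyhedron that is the closure of its
  connected interior and has connected complement. Such a set is a disc, so $\hat A$
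  is an annulus.
\end{proof}

To embed $\hat A$ in $M$ we separate its sheets, as in a Denjoy blow-up. Since
$\gamma$ bounds no compact subsurface, there is a homomorphism
$\kappa\colon\pi_1(L)\to\Z$ with $\kappa(\gamma)=1$. The cosets of
$\langle\gamma\rangle$ are represented by the elements $n\in\ker\kappa$, and
$a\in\pi_1(L)$ acts on them by $n\mapsto an\gamma^{-\kappa(a)}$. As $L$ is not
compact, $\pi_1(L)$ is free and has a bi-invariant total order. This action preserves
it. Hence the fibres of $\pi$ carry total orders that are preserved by path lifting.

A partition of unity on $L$ gives a continuous function $f$, defined on a compact
neighbourhood of $\hat A$, that is strictly increasing on fibres and vanishes on
$\hat K_\infty$. For small $\epsilon>0$ the map $p\mapsto Y^{\epsilon f(p)}(\pi(p))$
is an embedding. Let $A$ be the image of $\hat A$. It is an annulus in a local
cross-section, and it meets every orbit.

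Fix a box, and order those lifts of its plaques that lie in $\hat A$, first by height
and then by the order of the fibres. For small $\epsilon$, their images in $M$ are
disjoint graphs over the polygon $P$, stacked in this order. We call the closed
region between two consecutive ones a \emph{layer}. The layers tile $M$, and their
vertical segments over the interior of $P$ are excursions from $A$.

\begin{lemma}\label{lem:layers}
  Every layer $\ell$ has a vertical boundary segment that is an excursion from $A$
  and is contained in a layer $\ell'$, the \emph{successor} of $\ell$. The iterated
  successors of $\ell$ eventually belong to a central box.
\end{lemma}

\begin{proof}
  Let $\ell$ be bounded by the lifted plaques $p<q$. By Lemma~\ref{lem:annulus}(i)
  they lie over a single interval $J$. The door $g_J$ induces an order-preserving
  bijection from the lifted plaques over $J$ to those over $g_J(J)$. By
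  Lemma~\ref{lem:annulus}(ii), no lifted plaque strictly between $g_J(p)$ and
  $g_J(q)$ lies in $\hat A$. So the vertical segment of $\ell$ at the door meets $A$
  only in its endpoints, and it lies in a single layer $\ell'$ of the next box. By
  Lemma~\ref{lem:doors} the rank decreases until it is zero.
\end{proof}

Finally we normalise the picture near $\gamma$. Prolong the tongues far beyond all
other cells, and rescale $z$ separately on the two sides of $A_c$. We may then assume
the following for the solid torus
\[ R=S^1\times[-2,2]\times[-100,100]. \]
The part of $A$ inside $R$ consists of $A_c$ and the two spirals
\[ S^\pm=\{z=\pm3e^{-\theta};\ \theta\le0\}, \]
whose \emph{tips} are at $|z|=3$. The doors of non-central boxes lead to plaques
outside $R$. Above and below the open arcs where the tongues are attached to $A_c$,
no other part of $A$ touches the walls $|w|=2$ of $R$; here we use
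Lemma~\ref{lem:annulus}(iii). We reparametrise $Y$, as a continuous flow, so that it
is generated by $\partial_z$ on $R$.

\subsection{A flow that traps all orbits}

We modify $Y$ in two steps. First, we replace it on $R$ by the flow of
$\beta_1\partial_\theta+\rho_1\partial_z$, where $\beta_1,\rho_1$ are smooth functions
of $(w,z)$ such that
\begin{itemize}
\item $\rho_1\ge0$ is even in $z$, $\beta_1$ is odd in $z$, and $z\beta_1\ge0$;
\item $(\beta_1,\rho_1)=(0,1)$ outside a compact subset of $\{|w|<1,\ 1<|z|<5\}$;
\item $\rho_1$ vanishes exactly on $\{w=0,\ 2\le|z|\le4\}$, and $\beta_1=\sign z$
  near this set.
\end{itemize}
Call the new flow $Y_1$. The derivative of $\theta+\log|z|$ along $Y_1$ is
$\beta_1+\rho_1/z\neq0$. Hence $Y_1$ is transverse to $A$, and every forward orbit
outside the set $\{w=0,\ |z|<3\}\subseteq R$ still meets $A$. The circles in
$\{w=0,\ 2\le|z|<3\}$ are closed orbits disjoint from $A$. They converge to the two
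closed orbits $x^\pm$ at $z=\pm3$, which are excursions from the tip of $S^\pm$ to
itself. From now on, excursions are those of $Y_1$ from $A$.

Secondly, we insert a Wilson plug along $A$. Identify $A$ with $S^1\times[-3,3]$, and
a slightly larger transverse annulus with $S^1\times[-4,4]$, in such a way that the
coordinates $(\theta,w)$ agree with those of $A_c$ for $|w|\le1$. Use the time of
$Y_1$ as a third coordinate $z$ near this annulus. Together with the coordinates of
$R$ for $|w|\le1$, this gives, for small $\eta>0$, a chart
\[ \Omega=S^1\times\big([-4,4]\times[-2\eta,2\eta]\ \cup\
   [-1,1]\times[-\tfrac52,\tfrac52]\big) \]
in which $Y_1$ is generated by $\beta_1\partial_\theta+\rho_1\partial_z$. Let $\phi$ be
obtained from $Y_1$ by replacing this vector field on $\Omega$ with
$\beta\partial_\theta+\rho\partial_z$, where $\beta,\rho$ are smooth functions of
$(w,z)$ such that
\begin{itemize}
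\item $\rho\ge0$ is even in $z$ and $\beta$ is odd in $z$;
\item $(\beta,\rho)=(\beta_1,\rho_1)$ near $\partial\Omega$ and for $|z|\ge9/4$;
\item $\rho$ vanishes exactly on $\{|w|\le3,\ |z|=\eta\}\cup\{w=0,\ |z|\ge\eta\}$,
  and $\beta=\sign z$ near this set.
\end{itemize}
In the chart $\Omega$, let
\[ C=S^1\times[-3,3]\times[-\eta,\eta],\qquad
   B=S^1\times\{0\}\times[-\tfrac94,\tfrac94], \]
and let $M'=M\setminus(C\cup B)$. The top and bottom of $C$ are annuli of closed
orbits of $\phi$, which we call the \emph{faces}.

On $M'\cap\Omega$ let $\psi(w,z)$ be the primitive in $z$ of
$\beta/\rho-\beta_1/\rho_1$ that vanishes near $\partial\Omega$ and for $|z|\ge9/4$.
It exists for $|w|>3$ as well, because the integrand is odd. The map
$\Phi(\theta,w,z)=(\theta+\psi(w,z),w,z)$ extends by the identity to a homeomorphism
of $M'$. It conjugates the time change of $Y_1$ by $\rho/\rho_1$ to $\phi$. This
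describes all orbits of $\phi$.
\begin{itemize}
\item[(a)] The closed orbits are the circles in the faces and the circles $Q_z$,
  $\eta\le|z|<3$. Here $Q_z$ is the circle $w=0$ at height $z$ in $R$ if
  $|z|\le9/4$, and the image of this circle under $\Phi$ otherwise.
\item[(b)] Each excursion $x$ gives an orbit $O(x)=\Phi(x\setminus C)$, which runs
  from a circle in the top face to a circle in the bottom face.
\item[(c)] The remaining orbits lie in $C$ and run from a circle in the bottom face
  to a circle in the top face.
\end{itemize}
Let $O^\pm=O(x^\pm)$. As $z\to\pm3$, the circles $Q_z$ pass closer and closer to a
side $|w|=3$ of $C$. Their limit points lie in this side or in $O^\pm$, and every
open set that meets $O^\pm$ meets all $Q_z$ with $z$ close to $\pm3$.

\subsection{Moving the closed orbits}

By Lemma~\ref{lem:periodic} we can cheaply contract a face towards its middle circle
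$Q_{\pm\eta}$, and we can cheaply push the circles $Q_z$ along any compact part of
their family. For the latter we use the chart $\Omega$ where $|z|<5/2$ and the image
under $\Phi$ of the coordinates of $R$ where $|z|>9/4$. The two charts agree on their
overlap.

\begin{proposition}\label{pro:reach}
  Let $x_0\in Q_\eta$. Then $x_0\reach y$ for all $y\in M$.
\end{proposition}

\begin{proof}
  Let $E=\{y;\, x_0\reach y\}$, and recall that $E$ is closed and invariant. By
  Lemma~\ref{lem:periodic} it contains all $Q_z$ with $z>0$. So it contains $O^+$,
  and hence a circle of the bottom face. By Lemma~\ref{lem:periodic} again it
  contains $Q_{-\eta}$ and all $Q_z$ with $z<0$, and hence $O^-$. Further, the
  circles $Q_z$ accumulate on a point of $S^1\times\{\pm3\}\times\{0\}\subseteq C$.
  Lemma~\ref{lem:strip} applies to every arc in $C\cap\{z=0\}$, because its orbits
  converge uniformly to the faces, with $w$ constant and eventually with
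  $\dot\theta=\pm1$. Thus $C\subseteq E$.

  Call an excursion $x$ \emph{reached} if $O(x)\subseteq E$. There are two rules.
  \begin{itemize}
  \item[(1)] If the excursion varies continuously along an arc of initial points in
    $A$, and one member of this family is reached, then all are. This follows from
    Lemma~\ref{lem:strip}, applied to the image under $\Phi$ of the corresponding arc
    at the level $z=2\eta$ of $\Omega$. Equicontinuity holds for the same reason as
    above.
  \item[(2)] An excursion that lies in the closure of a union of reached excursions
    is reached, since $E$ is closed.
  \end{itemize}

  Consider the excursions that start on $S^+$ at a height $3\le z\le3e^2$. Along
  them $z$ does not decrease, and they end when $\theta+\log z$ has grown by one. So
  they form a continuous family over a strip. It contains $x^+$, and hence all its
  members are reached by (1). Those that start at a height $z\ge3e$ are unaffected
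  by the passage from $Y$ to $Y_1$, and they fill a layer $\ell^+$ of the upper
  central box. The same holds for the mirror images in $\{z<0\}$, which yield a
  layer $\ell^-$.

  Now let $\ell$ be a layer that does not lie between $\ell^+$ and $\ell^-$ in $R$.
  On $\ell$ we have $Y_1=Y$. By Lemma~\ref{lem:layers} its successors arrive in a
  central box and then follow the channel between two turns of a tongue, until they
  equal $\ell^+$ or $\ell^-$. Suppose that the excursions in the interior of the
  successor $\ell'$ are reached. Then so is the boundary excursion of
  Lemma~\ref{lem:layers}, by (2), and hence so are the excursions in the interior of
  $\ell$, by (1). By induction this applies to all layers under consideration.

  It remains to treat the region between $\ell^+$ and $\ell^-$, and by symmetry its
  upper half. A point there with $0<|w|<2$ lies either on one of the excursions from
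  $S^+$ considered above, or on an excursion from $A_c$ to $S^+$. Fix the sign of
  $w$. For each value of $w$, exactly one excursion from $A_c$ ends at the tip of
  $S^+$, and the others form a continuous family over a disc. This family extends to
  the wall $|w|=2$ over a subarc of the arc where a tongue is attached. The
  excursions over this subarc lie in layers outside $R$, so they are reached by (2),
  and the whole family is reached by (1).

  Thus the reached excursions cover a dense subset of $M'$, and $E=M$.
\end{proof}

So far we have moved a single orbit. The next lemma lets all others follow.

\begin{lemma}\label{lem:all}
  If an open set $W$ meets $O^+$ and $O^-$, then there are arbitrarily cheap $g$ such
  that every orbit of $\phi$ meets $g^{-1}(W)$.
\end{lemma}

\begin{proof}
  Choose an open set $V\subseteq W$ that meets $O^+$ and $O^-$ and whose closure is
  disjoint from $C$. There is $z_1<3$ such that $V$ meets all $Q_z$ with
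  $|z|\ge z_1$. Lemma~\ref{lem:periodic}, applied to both families, gives an
  arbitrarily cheap $g_1$ that maps each $Q_z$ to some $Q_{z'}$ with $|z'|\ge z_1$.
  If its support is thin enough, it is the identity on all $Q_z$ with $|z|\ge z_2$,
  for some $z_2\in(z_1,3)$. The open set $W_1=g_1^{-1}(W)$ meets all $Q_z$, and for
  $|z|\ge z_2$ it does so inside $V$. Since it meets $Q_{\pm\eta}$, there is
  $\delta>0$ such that it meets all circles of the faces with $|w|\le\delta$.

  By Lemma~\ref{lem:periodic} there is an arbitrarily cheap $g_2$ that contracts both
  faces into $\{|w|\le\delta\}$ and fixes the points of $\Omega$ with $w=0$. We take
  its support so close to the faces that it misses $V$ and meets the circles $Q_z$
  with $|z|\le z_2$ only in such points. Then all closed orbits meet
  $g_2^{-1}(W_1)$. By (a)--(c) every orbit converges to a closed orbit, so
  $g=g_1g_2$ is as required by \eqref{eq:comp}.
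\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $U$ be open and nonempty, and let $\epsilon>0$. By
  Proposition~\ref{pro:reach} there is an $\epsilon$-cheap $g_1$ such that
  $g_1^{-1}(U)$ meets $Q_\eta$. Let $g_2$ be a sufficiently cheap contraction of the
  top face such that $W=(g_1g_2)^{-1}(U)$ meets all circles of this face. By (b), $W$
  meets $O^+$ and $O^-$. Lemma~\ref{lem:all} and \eqref{eq:comp} now give the
  hypothesis of Lemma~\ref{lem:baire}.
\end{proof}

\section{On minimal flows on aspherical three-manifolds}\label{sec:app}

The step from Theorem~\ref{thm:main} to parts (i) and (ii) of Theorem~B is the
following.

\begin{theorem}\label{thm:depth}
  Suppose that $M$ has a co-orientable foliation of finite depth with finitely many
  compact leaves, all of genus at least two. Then $M$ has a co-orientable minimal
  foliation with a contracting curve, and hence a minimal flow.
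\end{theorem}

\subsection{Notions and preliminaries}

Compact leaves have \emph{depth} $0$. A leaf has depth at most $k$ if the set on which
its ends accumulate consists of leaves of depth less than $k$. A foliation has
\emph{finite depth} if the depths of its leaves are bounded. In this case every leaf
has a compact leaf in its closure. We use the following known facts.
\begin{itemize}
\item[(F1)] If $M$ is irreducible and $b_1(M)>0$, then $M$ has a co-orientable taut
  foliation of finite depth \cite{Gabai}. If $M$ is hyperbolic, its compact leaves
  have genus at least two, as they are incompressible.
\item[(F2)] If a co-orientable foliation has compact leaves, then either one of them
  is the fibre of a fibration over the circle, or they are contained in finitely many
  disjoint sets, each of which is a leaf or a product $\Sigma\times[0,1]$ bounded by
  two leaves (see \cite{BF}).
\item[(F3)] A co-orientable minimal $C^2$ foliation with non-trivial holonomy has a
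  leaf with non-trivial linear holonomy (Ghys, see \cite[Section 1.2]{ET}). If it has
  no holonomy, then it is topologically conjugate to the foliation given by a closed
  one-form \cite{Sacksteder}. In that case $b_1(M)\ge2$ by minimality, and $M$ fibres
  over the circle \cite{Tischler}.
\item[(F4)] A closed aspherical three-manifold has a finite cover that fibres over
  the circle, or covers the unit tangent bundle of a hyperbolic surface, or is cut by
  tori into pieces $\Sigma_i\times S^1$ with $\chi(\Sigma_i)<0$ such that the two
  fibre classes on each torus are linearly independent. This follows from
  geometrisation and \cite{Agol,PW}; see \cite{AFW}.
\item[(F5)] In the universal cover of $\mathrm{PSL}_2(\R)$, acting on $\R$ and
  commuting with $\Z$, every translation by at most $1/2$ is a commutator \cite{EHN}.
\end{itemize}
Note also that every increasing homeomorphism of $[0,1]$ is conjugate to its square,
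and is therefore a commutator. Finally, a product $\Sigma\times[0,1]$ with $\Sigma$
of positive genus has a foliation of depth one whose compact leaves are the two
boundary components. It is obtained by suspending an epimorphism
$\pi_1(\Sigma)\to\Z$, where $\Z$ acts on $[0,1]$ without interior fixed points. We
call it the \emph{standard foliation}.

\subsection{Construction of minimal foliations}

We remove the compact leaves by cutting and regluing along transverse annuli.
Operations of this kind are due to Gabai \cite{Gabai}, and the instability of compact
leaves of higher genus was studied in \cite{BF}.

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
  We modify the foliation in disjoint neighbourhoods of the compact leaves. Let
  $\Sigma$ be one of them.

  We first simplify the holonomy on each side of $\Sigma$. As $\Sigma$ is isolated
  among the compact leaves, every leaf that meets a short transversal $(0,\delta)$
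  accumulates on $0$. Such a leaf of least depth meets $(0,\delta)$ in a discrete
  set. So the holonomy has an orbit $t_k\searrow0$, on which it acts by shifts
  through an epimorphism $u\colon\pi_1(\Sigma)\to\Z$. Cutting $\Sigma$ along a simple
  curve dual to $u$ gives a surface $\Sigma'$ of positive genus with two boundary
  components. The given side of $\Sigma$ is filled by foliated interval bundles
  $P_k$, $k\ge k_0$, over $\Sigma'$, with fibres $[t_{k+1},t_k]$, where the outgoing
  boundary annulus of $P_k$ is the incoming one of $P_{k+1}$. The holonomy along the
  incoming annulus of $P_{k_0}$ is a commutator. We can therefore refoliate $P_{k_0}$
  without changing this annulus, such that the holonomy along the outgoing annulus
  becomes trivial. On all later $P_k$ we use product foliations.

  Afterwards every leaf still has a compact leaf in its closure. In a suitable
  transverse coordinate, the holonomy of a loop $x$ in $\Sigma$ is
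  \[ t\mapsto2^{-u_\pm(x)}t\qquad\text{for }\pm t\ge0, \]
  with non-zero classes $u_\pm\in H^1(\Sigma;\Z)$.

  The common kernel of $u_+$ and $u_-$ has rank at least two. So it contains the
  class of a non-separating simple curve $a$ that is not proportional to the
  Poincar\'e dual of $u_+$ or of $u_-$. Let $y$ be a simple curve that crosses $a$
  once. By the choice of $a$, neither $u_+$ nor $u_-$ vanishes on the connected
  surface $\Sigma\setminus(a\cup y)$. Choose a loop $x$ in it with $u_+(x)>0$ and
  $u_-(x)\ne0$. Its holonomy $H$ satisfies $H(t)=\mu t$ for $t\ge0$, with
  $0<\mu<1$.

  A thin transverse annulus $a\times[-\delta,\delta]$ is foliated by circles. Cut
  along it and reglue by a homeomorphism of $[-\delta,\delta]$ that is the identity
  near the endpoints. This changes neither $M$ nor the holonomy over
  $\Sigma\setminus a$. For small $\epsilon$ we can choose the homeomorphism such that
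  the holonomy along $y$ becomes
  \[ G(t)=(1-\mu)t+\mu\epsilon\qquad\text{for }|t|\le2\epsilon. \]
  The contractions $H$ and $G$ map $I_\Sigma=[0,\epsilon]$ onto two intervals whose
  union is $I_\Sigma$. Hence every leaf through $I_\Sigma$ is dense in $I_\Sigma$, and
  so in the open set $U_\Sigma$ formed by the leaves that meet the interior of
  $I_\Sigma$.

  Every leaf lies in some $U_\Sigma$. To see this, follow the old leaf until it comes
  close to some $\Sigma$ or hits one of the annuli, then apply a high power of $H$ or
  $H^{-1}$, and finally apply $G$. Two of the sets $U_\Sigma$ are equal or disjoint,
  since each leaf is dense in the sets that contain it. As $M$ is connected, the new
  foliation is minimal.

  The curve $y$ lifts at height $\epsilon$ to a simple closed curve with holonomy
  $G$. From either side of it one can run to infinity in its leaf, by following a
  path to $x$ in $\Sigma\setminus(a\cup y)$ and winding along $x$. So it bounds no
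  compact subsurface and is contracting.
\end{proof}

\begin{proof}[Proof of Theorem~B(i) and (ii)]
  For (ii), cut the bundle along a fibre, insert the standard foliation and apply
  Theorem~\ref{thm:depth}. For (i), take the foliation of (F1). By (F2), either (ii)
  applies, or we can insert the standard foliation into finitely many product
  regions such that only finitely many compact leaves remain. Then
  Theorem~\ref{thm:depth} applies.
\end{proof}

\begin{proof}[Proof of Theorem~A]
  By Theorem~\ref{thm:main} we may assume that the foliation is $C^2$. Linear
  holonomy is a homomorphism on the first homology group of a leaf, which is
  generated by simple closed curves. If it is non-trivial, one of these curves is
  contracting for a suitable orientation. Otherwise $M$ fibres over the circle and
  $b_1(M)\ge2$, by (F3). If the fibre has genus at least two, Theorem~B(ii) applies.
  In the remaining case $M$ is a torus bundle with unipotent monodromy. It is then
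  the mapping torus of a map $(x,y)\mapsto(x+\alpha_1,y+kx+\alpha_2)$ with
  $1,\alpha_1,\alpha_2$ rationally independent, which is minimal \cite{Furstenberg}.
\end{proof}

\begin{proof}[Proof of Theorem~B(iii)]
  We go through the cases of (F4). Bundles with fibre of higher genus are covered by
  (ii). A torus bundle has a finite cover whose monodromy is unipotent, or hyperbolic
  with positive eigenvalues. The first case was treated above. In the second case,
  and for finite covers of unit tangent bundles, Theorem~A applies to the weak stable
  foliation of the suspension flow or of the geodesic flow.

  It remains to consider a union of pieces $\Sigma_i\times S^1$. Orient their fibres,
  and choose on each torus an irrational linear foliation, co-oriented such that both
  fibres are positively transverse to it. On the boundary of $\Sigma_i\times S^1$
  these foliations are suspensions of translations of $\R$. Let $e_i$ be the sum of
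  their translation lengths. By (F5), they extend to a smooth foliation of the piece
  transverse to the fibres, provided that the genus of $\Sigma_i$ is at least
  $2|e_i|$.

  For every large prime $p$ there is a finite cover that induces the cover
  corresponding to $(p\Z)^2$ on each torus \cite{Hempel}. It is assembled from pieces
  $\Sigma_i'\times S^1$, where $\Sigma_i'\to\Sigma_i$ has some degree $d_i$, and where
  the fibre and each boundary curve are covered with degree $p$. If $\Sigma_i$ has
  $b_i$ boundary curves, then the genus $g_i'$ of $\Sigma_i'$ and the new sum $e_i'$
  satisfy
  \[ 2g_i'-2=d_i\big(|\chi(\Sigma_i)|-b_i/p\big),\qquad e_i'=d_ie_i/p. \]
  So for large $p$ we obtain a smooth co-oriented foliation of the cover. Inside a
  piece, every leaf meets a boundary torus and is dense in it. Its closure therefore
  contains a fibre, and thus the whole piece. Hence the foliation is minimal, and
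  Theorem~A applies.
\end{proof}

\begin{remark}
  An invariant probability measure of a minimal flow on $M$ has full support and no
  atoms. By the Oxtoby--Ulam theorem \cite{OU}, the flows of Theorems~A and~B can
  therefore be chosen to preserve volume.
\end{remark}

\begin{remark}
  Minimality of the foliation allowed us to place the whole annulus $A$ next to a
  single leaf. We do not know whether an arbitrary co-orientable taut foliation
  suffices when $M$ is a rational homology sphere.
\end{remark}

We end by returning to the maximal equicontinuous factor. A classical argument shows
that the flows in parts (i) and (ii) of Theorem~B have no rotational factors at all.

\begin{corollary}\label{cor:mef}
  Each manifold in Theorem~B(i) and (ii) carries a minimal flow with trivial maximal
  equicontinuous factor. In particular, this flow is topologically weakly mixing.
\end{corollary}

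\begin{proof}
  A minimal flow on $M$ with non-trivial MEF has a factor map to a rotation flow on
  the circle. A fibre of this map is a global cross-section, and hence a closed
  orientable surface \cite{Whitney}. The flow is the suspension of the return map to
  one of its components. This map is minimal, so the component is a torus by Fuller's
  theorem \cite{Fuller}. None of the manifolds in Theorem~B(i) and (ii) is a torus
  bundle.
\end{proof}

\end{document}
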